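\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}[defin]{Example}
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{coroll}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\allowdisplaybreaks

\title{\Large\bfseries\textsc{On Calder\'on's uniqueness theorem for operators\\
with non-Lipschitz coefficients:\\ the sharp modulus of continuity}}
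\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We determine the moduli of continuity $\omega$ of the principal coefficients for which
Calder\'on's uniqueness theorem for operators with simple characteristics is valid. They are exactly those for which
$$\int_1^\infty\frac{dy}{e^y\,\omega(e^{-y})+y^{3/2}\,\omega(y^{-1/2})}=+\infty .$$
In particular, the theorem holds for equations and systems of any order with log-Lipschitz principal
coefficients and bounded lower order terms. On the other hand, it fails for some moduli satisfying Osgood's condition,
already for a real operator of order four in three variables. We also treat double non-real characteristic
roots, under a slightly stronger condition which again includes the log-Lipschitz class. For elliptic operators, with
simple or double roots, we prove that Osgood's condition is enough.}

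\paragraph*{2020 Mathematics Subject Classification:}{\small 35A02 (primary); 35B60, 35R05, 35S50 (secondary).}

\paragraph*{Keywords:}{\small Cauchy problem, simple characteristics, Carleman estimates, log-Lipschitz regularity,
Osgood condition, non-uniqueness.}

\section{Introduction}

This paper is about local uniqueness in the non-characteristic Cauchy problem for operators with principal part
\begin{equation}\label{eq:P}
P=\sum_{|\alpha|=m}a_\alpha(z)\,D^\alpha,\qquad z\in\R^{1+n},\quad D=-i\p,
\end{equation}
and bounded lower order terms, when the $a_\alpha$ are not Lipschitz continuous.

Calder\'on \cite{Cal58,Cal62} proved that uniqueness holds if the principal coefficients are real and sufficiently
regular, and the characteristic roots are simple. Non-real roots may also be double, provided they are regular functions; see
\cite{Nir}. The theorem makes no assumption on the type of the operator: some roots may be real and others not.
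H\"ormander \cite{H59,H63} showed that, for simple roots, $C^1$ coefficients suffice, and Lipschitz ones in the elliptic case, where
he also treated products of two operators. We refer to \cite{Ler} for an account of the theory.
All these proofs differentiate the coefficients once.

Below Lipschitz regularity, two special classes have been studied. For \emph{second order elliptic} operators,
Pli\'s \cite{Plis} showed that H\"older continuity of every exponent less than $1$ is not enough. The relevant condition on the modulus of
continuity $\omega$ is that of Osgood,
\begin{equation}\label{eq:Osgood}
\int_0^1\frac{ds}{\omega(s)}=+\infty .
\end{equation}
Tarama \cite{Tar} obtained local uniqueness for real non-Lipschitz coefficients by means of a Carleman weight adapted to $\omega$.
In divergence form, Mandache \cite{Man} gave a counterexample whenever \eqref{eq:Osgood} fails, and Jeznach \cite{Jez} recently proved
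strong unique continuation under \eqref{eq:Osgood} and some additional hypotheses on $\omega$. The same condition governs backward uniqueness
for parabolic equations, by the work of Del Santo and Prizzi \cite{DP}.

For \emph{hyperbolic} operators, log-Lipschitz coefficients give energy estimates with a finite loss of derivatives
\cite{CDS,CL}. Local uniqueness was deduced from such estimates in \cite{CM} for wave equations, and in \cite{CDFM} for microlocally
symmetrizable systems. For H\"older coefficients it may fail \cite{CJS}.

\medbreak
The two theories use different tools: a convex weight in the first, a Sobolev index which decreases with time in
the second. To our knowledge, no version of Calder\'on's theorem for general operators was available below Lipschitz regularity.
Here we prove such a version, and we find the exact range of moduli for which it holds. Set
\begin{equation}\label{eq:ell}
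\ell(r):=r\,\omega(1/r),\qquad r\geq1 .
\end{equation}
We show (Corollary \ref{c:iff}) that the theorem on simple characteristics is true for coefficients with modulus $\omega$ if and only if
\begin{equation}\label{eq:sharp}
\int_1^\infty\frac{dy}{\ell(e^y)+y\,\ell(\sqrt y)}=+\infty .
\end{equation}
This condition is satisfied by $s\log(1/s)$, by $s\log(1/s)\log\log(1/s)$, and so on.

If either term of the denominator in \eqref{eq:sharp} is deleted, a change of variable turns the condition into \eqref{eq:Osgood}.
Nevertheless, \eqref{eq:sharp} is strictly stronger than \eqref{eq:Osgood}. Let us explain informally where the two terms come from. Consider a
solution which has size $e^{-y}$ at a given time. An oscillating mode, attached to a real root, can decay by parametric resonance at a rate of about $\ell(e^y)$.
A chain of exponential modes, attached to a non-real root, can reach a rate of about $y\,\ell(\sqrt y)$. Under Osgood's condition, neither mechanism alone brings the solution to zero in
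finite time. But if $P$ has roots of both kinds, the solution can use at each moment the faster of the two. This is how our counterexample works.

The positive result follows from a Carleman estimate. We separate the roots by paradifferential projectors, which are smoothed in time at the
scale $1/|\xi|$ as in \cite{CDFM}; this device goes back to \cite{CDS}. Each error term $R$ of the calculus then satisfies
$$\|Rv\|_{L^2}\leq C\bigl(\ell(r)\,\|v\|_{L^2}+\omega(1/r)\,\|v\|_{H^1}\bigr)\qquad\mbox{for every } r\geq1 .$$
The point is that $r$ can be chosen afterwards, at each time and for each component separately. Let $e^{\phi(t)}$ be the Carleman weight.
For non-real roots we take $r=|\phi'|$, and ellipticity controls the $H^1$ norm. For real roots we take $r=|\phi'|e^{\phi}$, which
removes the weight from the $H^1$ norm. That norm is then controlled by the a priori regularity of the solution, in the spirit of Yudovich's argument \cite{Yud}.
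Condition \eqref{eq:sharp} is what is needed to construct a weight which suits both choices.

\medbreak
The paper is organized as follows. Section \ref{s:results} contains the hypotheses and the statements. In Section \ref{s:tools} we set up the symbolic calculus
and construct the weights. The Carleman estimate is proved in Section \ref{s:carleman}, and uniqueness in Section \ref{s:local}.
Section \ref{s:counter} contains the counterexamples.

\subsection*{Notations}
We write $z=(t,x)\in\R\times\R^n$, with $n\geq1$, and $(\sigma,\xi)$ for the dual variables. We set $\jp{\xi}=(1+|\xi|^2)^{1/2}$, and
$\jp D$ is the corresponding multiplier in $x$. The norm and the scalar product of $L^2(\R^n_x)$ are $\|\cdot\|$ and $(\cdot,\cdot)$.
An operator has \emph{order} $k$ if it is bounded from $H^{s+k}(\R^n)$ to $H^s(\R^n)$ for all $s$, uniformly in $t$.

\section{Definitions and main results}\label{s:results}

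\subsection{The hypotheses}

A \emph{modulus of continuity} is a continuous, concave, strictly increasing function $\omega:[0,1]\to[0,1]$ with $\omega(0)=0$ and $\omega(1)=1$.
We denote by $C^\omega$ the space of bounded functions such that $|a(z)-a(z')|\leq C\,\omega(|z-z'|)$ for $|z-z'|\leq1$, with its natural norm.
By concavity, the function $\ell$ in \eqref{eq:ell} is nondecreasing, $\ell(r)/r$ is decreasing, and $1\leq\ell(r)\leq r$.
For $d\in\{1,2\}$ we consider the condition
$$\int_1^\infty\frac{dy}{\ell(e^y)+y\,\ell(y^{d/2})}=+\infty .\leqno{(O_d)}$$
Thus $(O_1)$ is \eqref{eq:sharp}, and $(O_2)\Rightarrow(O_1)\Rightarrow\eqref{eq:Osgood}$.

\begin{ex}
Let $\omega(s)$ be comparable near $0$ to $s\,\log_1(1/s)\cdots\log_k(1/s)$, where $\log_j$ is the $j$-th iterated logarithm. Then the denominator in $(O_2)$
is $O(y\log_1y\cdots\log_ky)$, so $(O_2)$ holds. The case $k=1$ is the log-Lipschitz class.
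\end{ex}

Let $P$ be given by \eqref{eq:P} near the origin, where the $a_\alpha$ are complex $N\times N$ matrices of class $C^\omega$, and let $p(z,\sigma,\xi)$ be its symbol.
Let $\Sigma$ be an oriented $C^2$ hypersurface through $0$. We choose linear coordinates in which $\Sigma=\{t=\psi(x)\}$, with $\psi(0)=0$ and $\nabla\psi(0)=0$.
We always assume that $\Sigma$ is non-characteristic, that is, $\det p(0,1,0)\neq0$.

\begin{defin}
$P$ has the \emph{uniqueness property} across $\Sigma$ at $0$ if every $u$ which is of class $H^m$ near $0$, vanishes for $t<\psi(x)$, and satisfies
\begin{equation}\label{eq:ineq}
|Pu|\leq C\sum_{|\alpha|<m}|D^\alpha u|\qquad\mbox{almost everywhere,}
\end{equation}
vanishes in a neighborhood of $0$.
\end{defin}

Inequality \eqref{eq:ineq} says that $u$ solves an equation with principal part $P$ and bounded measurable lower order coefficients.

\begin{defin}\label{d:calderon}
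Let $d\in\{1,2\}$. We say that $P$ satisfies \emph{Calder\'on's conditions with multiplicity $d$} if the following holds for every $\xi_0\in\mathbb S^{n-1}$.
On a neighborhood of the base point $(z,\eta,\xi)=(0,0,\xi_0)$ in $\R^{1+n}\times\R^n\times\mathbb S^{n-1}$ there are complex functions $\lambda_1,\dots,\lambda_J$,
smooth in $\xi$, which together with each of their $\xi$-derivatives are $C^\omega$ in $(z,\eta)$ uniformly in $\xi$, and such that:
\begin{itemize}
\item[\bf(H-1)] the matrix $\prod_j(\sigma-\lambda_j)\;p(z,\sigma,\xi+\sigma\eta)^{-1}$ is a polynomial in $\sigma$;
\item[\bf(H-2)] at the base point, each real value is taken by at most one of the $\lambda_j$, and each non-real value by at most $d$ of them;
\item[\bf(H-3)] if $\lambda_j$ is real at the base point, then it is real on the whole neighborhood.
\end{itemize}
\end{defin}

For $N=1$, \textbf{(H-1)} says that the list $\lambda_1,\dots,\lambda_J$ contains the characteristic roots, with their multiplicities.
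For systems it allows semisimple roots of any constant multiplicity.

\begin{ex}\label{ex:simple}
We say that $P$ has \emph{simple characteristics} if $\sigma\mapsto\det p(0,\sigma,\xi)$ has simple roots for every $\xi\neq0$.
The roots are then smooth functions of the coefficients and of $(\eta,\xi)$. If moreover the $a_\alpha$ are real, or if $P$ is elliptic, Definition \ref{d:calderon} is satisfied with $d=1$.
\end{ex}

\begin{ex}
If $p$ is the product of two scalar symbols as in Example \ref{ex:simple}, with no common real root, then Definition \ref{d:calderon} is satisfied with $d=2$.
This covers $\sum a_{ij}b_{kl}D_iD_jD_kD_l$, for any two real positive definite matrices $a,b$ of class $C^\omega$.
\end{ex}

\subsection{Uniqueness and non-uniqueness}

Here is the positive result.

\begin{thm}\label{t:uniq}
Let $P$ have $C^\omega$ coefficients and satisfy Calder\'on's conditions with multiplicity $d\in\{1,2\}$. Assume that one of the following holds:
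\begin{itemize}
\item[(i)] $\omega$ satisfies $(O_d)$;
\item[(ii)] $P$ is elliptic and $\omega$ satisfies Osgood's condition \eqref{eq:Osgood}.
\end{itemize}
Then $P$ has the uniqueness property across $\Sigma$ at $0$.
\end{thm}

Condition $(O_1)$ cannot be weakened, even for smooth solutions and for coefficients which depend only on $t$.

\begin{thm}\label{t:counter}
Let $n\geq2$ and suppose that $\omega$ does not satisfy $(O_1)$. Then there are real functions $c_1,c_2\in C^\omega(\R)$, vanishing for $t\leq0$, and a
$C^\infty$ function $u$ defined near $0\in\R^{1+n}$, such that $0\in\mathrm{supp}\,u\subset\{t\geq0\}$ and \eqref{eq:ineq} holds for
\begin{equation}\label{eq:P4}
P=\p_t^4-\Delta_x^2-c_1(t)\,\p_{x_1}^4-c_2(t)\,\p_{x_2}^4 .
\end{equation}
\end{thm}

At the origin the roots of \eqref{eq:P4} are $\pm|\xi|$ and $\pm i|\xi|$. Hence the two theorems give the following characterization.

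\begin{coroll}\label{c:iff}
Let $n\geq2$. The uniqueness property holds for all operators with real $C^\omega$ principal coefficients and simple characteristics if and only if $\omega$ satisfies $(O_1)$.
\end{coroll}

Finally, this condition is different from Osgood's.

\begin{prop}\label{p:gap}
There is a modulus of continuity, with $\omega(s)=O(s\log^2s)$ as $s\to0$, which satisfies \eqref{eq:Osgood} but not $(O_1)$.
\end{prop}

\begin{rem}
\begin{itemize}
\item[(i)] For $\omega(s)\approx s\log^a(1/s)$, uniqueness under Calder\'on's conditions holds exactly when $a\leq1$, for $d=1$ as well as for $d=2$.
\item[(ii)] For non-elliptic operators with double non-real roots, $(O_2)$ is sufficient and $(O_1)$ is necessary. We do not decide the case of moduli which satisfy $(O_1)$ but not $(O_2)$.
\item[(iii)] Our operators are in non-divergence form and our solutions are in $H^m$. In the hyperbolic log-Lipschitz case, the results of \cite{CM,CDFM} allow rougher solutions,
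and are not contained in Theorem \ref{t:uniq}.
\end{itemize}
\end{rem}

\section{Tools: symbolic calculus and weight functions}\label{s:tools}

We first derive a calculus for $C^\omega$ symbols from the classical one for Lipschitz symbols. Then we construct the Carleman weights.

\subsection{Paradifferential calculus in the class $C^\omega$}

For $X=L^\infty$, $W^{1,\infty}$ or $C^\omega$ on $\R^{1+n}_z$, consider the matrix symbols $a(z,\xi)$, smooth in $\xi\in\R^n$, such that
$\|\p_\xi^\alpha a(\cdot,\xi)\|_X\leq C_\alpha\jp\xi^{k-|\alpha|}$ for all $\alpha$. We denote these classes by $\Gamma^k_\infty$, $\Gamma^k_\Lip$ and $\Gamma^k_\omega$.
We write $M_0(a)$ and $M_1(a)$ for seminorms of sufficiently high order in $\Gamma_\infty^k$ and $\Gamma^k_\Lip$.

Let $T_a$ be Bony's paradifferential operator in $x$, with $t$ as a parameter, and let $(\Delta_j)_{j\geq0}$ be a non-homogeneous Littlewood--Paley decomposition in $x$.
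We use the following facts; see \cite{Bony} and \cite[Chapters 5 and 6]{Met}.
\begin{itemize}
\item[\bf(P-1)] For $a\in\Gamma^k_\infty$, $T_a$ has order $k$, with norms $O(M_0(a))$. If $q$ depends only on $\xi$, then $T_q=q(D_x)$ and $T_{aq}=T_a\,q(D_x)$.
There is $j_0$ such that $\Delta_jT_a\Delta_{j'}=0$ for $|j-j'|>j_0$.
\item[\bf(P-2)] For $a\in\Gamma^k_\Lip$ and $b\in\Gamma_\Lip^{k'}$, the operator $T_aT_b-T_{ab}$ has order $k+k'-1$, with norms $O\bigl(M_0(a)M_1(b)+M_1(a)M_0(b)\bigr)$.
The operator $T_a^*-T_{a^*}$ has order $k-1$, with norms $O(M_1(a))$.
\item[\bf(P-3)] For a function $a\in W^{1,\infty}$, one has $\|(a-T_a)v\|\leq C\|a\|_{W^{1,\infty}}\|v\|_{H^{-1}}$.
\end{itemize}

We also need the regularization in time of \cite[Section 3.2.3]{CDFM}. Fix $\varrho\in C_0^\infty(\R)$ with integral $1$, and set
$$\wt a(t,x,\xi):=\int\jp\xi\,\varrho(\jp\xi s)\,a(t-s,x,\xi)\,ds,\qquad\wt T_a:=T_{\wt a}.$$
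The kernel $G(s,\xi)=\jp\xi\varrho(\jp\xi s)$ has integral $1$ in $s$, and $\int|s|^{i}\,|\p_s^j\p_\xi^\alpha G|\,ds\leq C\jp\xi^{j-i-|\alpha|}$ for $i,j\in\{0,1\}$. This gives:
\begin{itemize}
\item[\bf(P-4)] The map $a\mapsto(\wt a-a,\ \p_t\wt a)$ is continuous from $\Gamma^0_\infty$ to $\Gamma_\infty^0\times\Gamma^1_\infty$, and from
$\Gamma^0_\Lip$ to $\Gamma_\infty^{-1}\times\Gamma^0_\infty$.
\end{itemize}

\begin{defin}
For $v\in H^1(\R^n)$, let
$$\mc N(v):=\inf_{r\geq1}\Bigl(\ell(r)\,\|v\|+\omega(1/r)\,\|v\|_{H^1}\Bigr).$$
A family of linear operators $R(t):H^1\to L^2$ is a \emph{remainder} if $\|R(t)v\|\leq C\,\mc N(v)$, uniformly in $t$.
\end{defin}

Since $\|v\|\leq\mc N(v)$, an operator bounded on $L^2$ is a remainder. A remainder followed by such an operator is again a remainder.

\begin{prop}\label{p:calculus}
The following operators are remainders, with constants depending only on seminorms of the symbols and on norms of $B$:
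\begin{itemize}
\item[(i)] $T_aT_b-T_{ab}$, for $a\in\Gamma_\omega^k$ and $b\in\Gamma_\omega^{1-k}$;
\item[(ii)] $T_a^*-T_{a^*}$, for $a\in\Gamma^1_\omega$;
\item[(iii)] $(a-T_a)\,q(D_x)$, for a function $a\in C^\omega$ and a symbol $q(\xi)$ of order $1$;
\item[(iv)] $T_{\p_t\wt a}$, $\ B(\wt T_a-T_a)$ and $(\wt T_a-T_a)B$, for $a\in\Gamma^0_\omega$ and $B$ of order $1$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $r\geq1$. Let $a^r$ be the convolution of $a$, in the variable $z$, with a nonnegative smooth mollifier supported in $|z|\leq1/r$. Then
\begin{equation}\label{eq:moll}
M_0(a^r)\leq C,\qquad M_1(a^r)\leq C\,\ell(r),\qquad M_0(a-a^r)\leq C\,\omega(1/r).
\end{equation}
Replace $a$ and $b$ by $a^r$ and $b^r$ in any of the listed operators. By \textbf{(P-2)}, \textbf{(P-3)} and \textbf{(P-4)}, the new operator is bounded on $L^2$ with norm $O(\ell(r))$.
By \textbf{(P-1)} and \textbf{(P-4)}, it differs from the original one by an operator of norm $O(\omega(1/r))$ from $H^1$ to $L^2$. Since $r$ is arbitrary, the claim follows.
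\end{proof}

\subsection{Construction of the weights}

For $r\geq1$, let $\rho(r)\in[1,r]$ be the unique solution of $\rho=r\,\omega(1/\rho)$. The function $\rho$ is increasing, $\rho(r)/r$ is decreasing, and
\begin{equation}\label{eq:rho}
\rho(r)^2=r\,\ell(\rho(r)),\qquad\ell(r)\leq\rho(r).
\end{equation}
Define
$$\gamma_1(r):=\bigl(\rho(r)/r\bigr)^2=\omega\bigl(1/\rho(r)\bigr)^2,\qquad\gamma_2(r):=\omega(1/r).$$
Both functions are decreasing. By \eqref{eq:rho},
\begin{equation}\label{eq:gamma}
\gamma_2^2\leq\gamma_1\leq\gamma_2,\qquad r\,\gamma_d(r)\ \mbox{ is nondecreasing and at least } 1 .
\end{equation}

\begin{defin}\label{d:weight}
Let $K\geq2$, $T>0$ and $d\in\{1,2\}$. A \emph{$K$-weight} is a pair $(\phi,w)$ of functions on $[0,T]$ such that $\phi\geq0$ is $C^1$, the functions $\tau:=-\phi'\geq1$ and $w$ are Lipschitz, and
\begin{equation}\label{eq:W}
K\gamma_d(\tau)\leq w\leq1,\qquad-\tau'\geq w\,\tau^2,\qquad|w'|\leq w^{3/2}\,\tau
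\end{equation}
almost everywhere. It is a \emph{strong} $K$-weight if, in addition,
\begin{equation}\label{eq:Ws}
\ell(\tau e^\phi)\leq\tau/K .
\end{equation}
\end{defin}

Note that $\tau\geq K$, by \eqref{eq:gamma} and \eqref{eq:W}. The next proposition is the only step in the proof of Theorem \ref{t:uniq} which uses an integral condition on $\omega$.

\begin{prop}\label{p:weights}
If $\omega$ satisfies \eqref{eq:Osgood}, then $K$-weights exist for all $K\geq2$ and $T>0$. If $\omega$ satisfies $(O_d)$, the same is true of strong $K$-weights.
\end{prop}

\begin{proof}
We look for $\tau$ and $w$ as functions of $y=\phi\geq1$.

\emph{Step 1: the required size of $\tau$.} Let $g(s):=\omega^{-1}(s)/s\in\,]0,1]$. Since $\omega^{-1}$ is convex, $g$ is nondecreasing, and locally Lipschitz on $]0,1[$. Set
$$\beta_1(y):=\frac{Ky}{g\bigl((Ky)^{-d/2}\bigr)},\qquad\beta_2(y):=\frac K{g(e^{-y}/K)} .$$
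From the definitions, for $\tau\geq1$,
\begin{equation}\label{eq:beta}
\tau\geq\beta_1(y)\iff K\gamma_d(\tau)\leq1/y,\qquad\qquad\tau\geq\beta_2(y)\iff\ell(\tau e^y)\leq\tau/K .
\end{equation}
Let $\beta:=\beta_1$ for the first assertion and $\beta:=\max(\beta_1,\beta_2)$ for the second. This function is nondecreasing and locally Lipschitz. We claim that
\begin{equation}\label{eq:div}
\int_1^\infty\frac{dy}{\beta(y)}=+\infty .
\end{equation}
Since $\omega^{-1}(s)\leq s$, we have $g(s)\leq s/\omega(s)=1/\ell(1/s)$. An integration by parts gives
$$\int_\veps^1g(s)\frac{ds}s=g(\veps)-1+\int_{\omega^{-1}(\veps)}^1\frac{ds}{\omega(s)}\geq-1+\int_\veps^1\frac1{\ell(1/s)}\frac{ds}s .$$
Moreover $\int_\veps^1(g(s)-g(cs))\,ds/s\leq\log(1/c)$ for $0<c\leq1$. So the nonnegative function $1/\ell(1/s)-g(cs)$ is integrable on $]0,1]$ for the measure $ds/s$.
Substituting $s=y^{-d/2}$ and $s=e^{-y}$, we find that
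$$\frac1{y\,\ell(y^{d/2})}-\frac K{\beta_1(y)}\qquad\mbox{and}\qquad\frac1{\ell(e^y)}-\frac K{\beta_2(y)}$$
are integrable on $[1,\infty[$. Now \eqref{eq:Osgood} says that $1/(y\ell(y^{d/2}))$ is not integrable, and $(O_d)$ says that its minimum with $1/\ell(e^y)$ is not integrable.
This proves \eqref{eq:div} in both cases.

\emph{Step 2: the function $w$.} Let $W_0(y):=K\gamma_d(\beta(y))$. It is nonincreasing, and $W_0(y)\leq1/y$ by \eqref{eq:beta}. Define $W$ by
$$W(y)^{-1/2}:=\inf_{s\geq1}\Bigl(W_0(s)^{-1/2}+\tfrac12|y-s|\Bigr).$$
Then $W_0\leq W\leq1$. Since $W^{-1/2}$ is $\frac12$-Lipschitz, $|W'|\leq W^{3/2}$. If $W(y)>\veps$, then $y$ is at distance less than $2\veps^{-1/2}$ from the set $\{W_0>\veps\}$, which is an interval starting at $1$. Hence
$$\int_1^\infty(W-W_0)\,dy=\int_0^1\bigl|\{W>\veps\geq W_0\}\bigr|\,d\veps\leq4 .$$

\emph{Step 3: the function $\tau$.} Set
$$h(y):=\max_{1\leq s\leq y}\ \beta(s)\exp\int_s^yW .$$
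Then $h$ is locally Lipschitz and $h\geq\beta$. Also $h'\geq Wh$, because $h\exp(-\int_1^yW)$ is nondecreasing.
To bound $h$, fix $s\leq y$ and let $\kappa=\beta(y)/\beta(s)\geq1$. By \eqref{eq:gamma}, $\beta W_0$ is nondecreasing. So on $[s,y]$ we have $W_0\leq\kappa W_0(y)\leq\kappa/y$, and
$$\int_s^yW\leq4+\int_0^y\min\Bigl(\frac1{s'},\frac\kappa y\Bigr)ds'=5+\log\kappa .$$
Therefore $h\leq e^5\beta$.

By \eqref{eq:div}, the solution of $\phi'=-h(\phi)$, $\phi(T)=1$, exists on all of $[0,T]$. Take $w=W(\phi)$. Then \eqref{eq:W} follows from Steps 2 and 3.
If $\beta\geq\beta_2$, then \eqref{eq:Ws} follows from \eqref{eq:beta}.
\end{proof}

\section{The Carleman estimate}\label{s:carleman}

In this section $(\phi,w)$ is a $K$-weight on $[0,T]$, and all integrals are taken in $t$ over $[0,T]$. \emph{The constants do not depend on $K$ or on the weight.}
Let $\mc H$ be the space of $v\in L^2(0,T;H^1)\cap H^1(0,T;L^2)$ with $v(0)=v(T)=0$. We set
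$$\|v\|_\tau^2:=\tau^2\|v\|^2+\|v\|^2_{H^1}.$$

\subsection{Scalar operators}

For a scalar symbol $\lambda\in\Gamma^1_\omega$, let
$$L_\lambda:=e^{\phi}\,(\p_t-iT_\lambda)\,e^{-\phi}=\p_t+\tau-iT_\lambda .$$
We begin with real symbols.

\begin{lemma}\label{l:real}
If $\lambda$ is real, then for all $v\in\mc H$
$$\int\tau^2\|v\|^2\leq C\int\Bigl(\|L_\lambda v\|^2+\mc N(v)^2\Bigr).$$
\end{lemma}

\begin{proof}
An integration by parts gives
$$2\,\Re\!\int(L_\lambda v,\tau v)=\int(2\tau^2-\tau')\|v\|^2+\int\tau\,\bigl(i(T_\lambda^*-T_\lambda)v,v\bigr).$$
Here $\tau'\leq0$ and $T_\lambda^*-T_\lambda$ is a remainder. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

For non-real symbols we use the convexity of $\phi$. As in \cite{CL,DP}, we mollify the symbol differently on each dyadic block.
The scale $1/\rho(2^j)$ balances the approximation error against the commutator terms.

\begin{lemma}\label{l:complex}
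Suppose that $|\Im\lambda|\geq c\jp\xi$, with $c>0$. If $K$ is large enough, then for $\nu\in\{0,1\}$ and all $v\in\mc H$
$$\int w^{1+\nu}\,\|v\|_\tau^2\leq C\int w^\nu\,\|L_\lambda v\|^2 .$$
\end{lemma}

\begin{proof}
Let $v_j=\Delta_jv$ and $\rho_j=\rho(2^j)$. Fix $j$, and write $\lambda^{\rho_j}=a+ib$, with $a,b$ real, for the mollified symbol of \eqref{eq:moll}.
Since $\Im\lambda$ has constant sign, $|b|\geq c\jp\xi$.

Decompose $-iT_{a+ib}=B+iH$, with $B$ and $H$ formally self-adjoint. They have order $1$, uniformly in $j$. By \textbf{(P-2)}, the operators $B-T_b$ and $H+T_a$ have order $0$, with norms $O(\ell(\rho_j))$.
It follows that $\p_tB$ and
$$[B,H]=[B-T_b,H]+[T_b,H+T_a]-[T_b,T_a]$$
have order $1$, with norms $O(\ell(\rho_j))$.

Put $X=\p_t+iH$, $Y=\tau+B$ and $f_j=(X+Y)v_j$. Using \eqref{eq:W} and the identity $2^j\ell(\rho_j)=\rho_j^2$, we get
\begin{align*}
2\,\Re(Xv_j,Yv_j)&=\frac d{dt}(Yv_j,v_j)-\tau'\|v_j\|^2+\bigl((i[B,H]-\p_tB)v_j,v_j\bigr)\\
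&\geq\frac d{dt}(Yv_j,v_j)+\bigl(w\tau^2-C\rho_j^2\bigr)\|v_j\|^2 .
\end{align*}
We multiply by $w^\nu$ and integrate by parts. By \eqref{eq:W} again,
$$\bigl|(w^\nu)'\,(Yv_j,v_j)\bigr|\leq\tfrac12\,w^\nu\bigl(\|Yv_j\|^2+w\tau^2\|v_j\|^2\bigr).$$
Since $\|f_j\|^2\geq\|Yv_j\|^2+2\,\Re(Xv_j,Yv_j)$, we obtain
\begin{equation}\label{eq:block}
\int w^\nu\bigl(\|Yv_j\|^2+w\tau^2\|v_j\|^2\bigr)\leq C\int w^\nu\bigl(\|f_j\|^2+\rho_j^2\|v_j\|^2\bigr).
\end{equation}
Next, by \textbf{(P-2)}, the operator $\jp D-T_{\jp\xi/b}\,B$ has order $0$, with norms $O(\ell(\rho_j))$. As $\ell(\rho_j)\leq\rho_j$,
$$\|v_j\|_{H^1}\leq C\bigl(\|Yv_j\|+\tau\|v_j\|+\rho_j\|v_j\|\bigr).$$
Together with \eqref{eq:block} and $w\leq1$, this gives
\begin{equation}\label{eq:block2}
\int w^{1+\nu}\|v_j\|_\tau^2\leq C\int w^\nu\bigl(\|f_j\|^2+\rho_j^2\|v_j\|^2\bigr).
\end{equation}

We now compare $f_j$ with $\Delta_jL_\lambda v$:
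$$f_j=\Delta_jL_\lambda v+i[\Delta_j,T_\lambda]v+i\,T_{\lambda-\lambda^{\rho_j}}v_j .$$
The norm of the last term is at most $C\,2^j\omega(1/\rho_j)\|v_j\|=C\rho_j\|v_j\|$. The commutator is a remainder, uniformly in $j$, by Proposition \ref{p:calculus}(i).
It annihilates $v_{j'}$ for $|j-j'|>j_0$. So the second term is bounded by $C\sum_{|j-j'|\leq j_0}\mc N(v_{j'})$, and
$\mc N(v_{j'})\leq C\ell(2^{j'})\|v_{j'}\|\leq C\rho_{j'}\|v_{j'}\|$. Summing \eqref{eq:block2} over $j$, we find
$$\int w^{1+\nu}\|v\|_\tau^2\leq C\int w^\nu\Bigl(\|L_\lambda v\|^2+\sum_j\rho_j^2\|v_j\|^2\Bigr).$$
Finally, since $\rho$ increases and $\rho(r)/r$ decreases, $\rho_j^2\leq\gamma_1(\tau)\max(\tau^2,4^j)$. Hence the last sum is at most $CK^{-1}w\|v\|_\tau^2$, and it is absorbed by the left-hand side when $K$ is large.
\end{proof}

\subsection{First order systems}

Let $A(z,\xi)$ be a finite sum of products $a(z)q(\xi)$, where $a\in C^\omega(\R^{1+n})$ is a square matrix and $q$ is a scalar symbol of order $1$.
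Let $A(z,D_x)$ be the corresponding sum of the operators $a(z)q(D_x)$. We make the following structural assumption.

\begin{itemize}
\item[\bf(S)] There are finitely many matrix symbols $\Pi_k\in\Gamma^0_\omega$, with $\sum_k\Pi_k=\Id$, each of which is of one of three types:
\begin{itemize}
\item[(R)] $\Pi_k(A-\lambda_k)=0$ for $|\xi|\geq2$, where $\lambda_k$ is real;
\item[(E1)] $\Pi_k(A-\lambda_k)=0$ for $|\xi|\geq2$, where $|\Im\lambda_k|\geq c\jp\xi$;
\item[(E2)] $\Pi_k(A-\lambda_k)(A-\mu_k)=0$ for $|\xi|\geq2$, where $|\Im\lambda_k|,\,|\Im\mu_k|\geq c\jp\xi$.
\end{itemize}
Here $\lambda_k,\mu_k\in\Gamma^1_\omega$ are scalar. Type (E2) occurs only if $d=2$.
\end{itemize}

\begin{thm}\label{t:carleman}
Assume \textbf{\emph{(S)}}. There are $C$ and $K_0$ with the following property. Let $K\geq K_0$ and let $(\phi,w)$ be a $K$-weight, which is strong if type \emph{(R)} occurs. Then, for all $U\in\mc H$,
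\begin{equation}\label{eq:carleman}
K\int e^{2\phi}\|U\|^2\leq C\int e^{2\phi}\,\bigl\|\p_tU-iA(z,D_x)U\bigr\|^2+C\int\|U\|^2_{H^1}.
\end{equation}
\end{thm}

The last term carries no weight, so it will do no harm in the uniqueness argument.

\begin{proof}
Let $v=e^\phi U$ and $F=e^\phi(\p_t-iA(z,D_x))U$. For $Q\in\Gamma^0_\omega$, \textbf{(P-4)} shows that $\wt T_Qv\in\mc H$. For a scalar $\lambda\in\Gamma_\omega^1$ we have
$$L_\lambda\wt T_Qv=\wt T_QF+T_{\p_t\wt Q}\,v+i\bigl(\wt T_Q\,A(z,D_x)-T_\lambda\wt T_Q\bigr)v .$$
By Proposition \ref{p:calculus}, this can be written as
\begin{equation}\label{eq:comm}
L_\lambda\wt T_Qv=\wt T_QF+i\,T_{Q(A-\lambda)}v+Rv,
\end{equation}
where $R$ is a remainder which does not depend on the weight.

Set $V_k=\wt T_{\Pi_k}v$, so that $v=\sum_kV_k$, and let
$$E:=\sum_k\mc N(V_k),\qquad\mc G:=\int\bigl(\|F\|^2+E^2\bigr)<+\infty .$$
We have $\|v\|\leq E$. By linearity, every remainder satisfies $\|Rv\|\leq\sum_k\|RV_k\|\leq CE$. A symbol with compact support in $\xi$ gives an operator bounded on $L^2$.
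So, for types (R) and (E1), \eqref{eq:comm} yields $\int\|L_{\lambda_k}V_k\|^2\leq C\mc G$. We now estimate $\mc N(V_k)$ for each type.

\emph{Type} (R). Lemma \ref{l:real} gives $\int\tau^2\|V_k\|^2\leq C\mc G$. Take $r=\tau e^\phi$ in the definition of $\mc N$. By \eqref{eq:Ws},
$$\mc N(V_k)\leq K^{-1}\bigl(\tau\|V_k\|+e^{-\phi}\|V_k\|_{H^1}\bigr)\leq K^{-1}\bigl(\tau\|V_k\|+C\|U\|_{H^1}\bigr).$$

\emph{Type} (E1). Lemma \ref{l:complex} with $\nu=0$ gives $\int w\|V_k\|_\tau^2\leq C\mc G$. Take $r=\tau$. By \eqref{eq:gamma} and \eqref{eq:W},
$$\mc N(V_k)^2\leq2\gamma_2(\tau)^2\|V_k\|_\tau^2\leq2K^{-1}w\,\|V_k\|_\tau^2 .$$

\emph{Type} (E2). Let $Q_k=\jp\xi^{-1}\Pi_k(A-\lambda_k)\in\Gamma^0_\omega$ and $Z_k=\wt T_{Q_k}v$. Since $Q_k(A-\mu_k)=0$ for $|\xi|\geq2$, identity \eqref{eq:comm} and Lemma \ref{l:complex} with $\nu=0$ give
$\int w\|Z_k\|_\tau^2\leq C\mc G$. By Proposition \ref{p:calculus}, $T_{\Pi_k(A-\lambda_k)}-\jp D\wt T_{Q_k}$ is a remainder. Hence \eqref{eq:comm} also gives
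$$\|L_{\lambda_k}V_k\|\leq\|Z_k\|_{H^1}+C\bigl(\|F\|+E\bigr).$$
Lemma \ref{l:complex} with $\nu=1$ now shows that $\int w^2\|V_k\|_\tau^2\leq C\mc G$. As $d=2$ in this case,
$$\mc N(V_k)^2\leq2\gamma_2(\tau)^2\|V_k\|_\tau^2\leq2K^{-2}w^2\,\|V_k\|_\tau^2 .$$

Adding the contributions of all $k$, we arrive at
$$K\int E^2\leq C\int\bigl(\|F\|^2+E^2+\|U\|_{H^1}^2\bigr).$$
For large $K$ the term $E^2$ on the right is absorbed. Since $\|v\|\leq E$, this proves \eqref{eq:carleman}.
\end{proof}

\section{Local uniqueness: proof of Theorem \ref{t:uniq}}\label{s:local}

Let $u$ satisfy \eqref{eq:ineq} and vanish for $t<\psi(x)$. We follow Calder\'on's reduction to a first order system, and we check that it leads to assumption \textbf{(S)}.

\subsection{Reduction to a first order system}

Choose $M$ such that $\psi(x)\geq-(M-1)|x|^2$ near $0$, and take $t+M|x|^2$ as the new time variable. In the new coordinates, $u$ is supported in $\{t\geq|x|^2\}$ and still satisfies an inequality of the form \eqref{eq:ineq}.
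The new principal symbol is $p(z,\sigma,\xi+\sigma\eta)$, with $\eta=2Mx$. We multiply it on the left by the inverse of the coefficient of $\sigma^m$. Keeping the same notation, we have
$$p(z,\sigma,\xi)=\sigma^m\,\Id+\sum_{j<m}p_j(z,\xi)\,\sigma^j,$$
with $C^\omega$ coefficients. Conditions \textbf{(H-1)}--\textbf{(H-3)} hold for this symbol with $\eta=0$, the $\lambda_j$ being now functions of $(z,\xi)$.

Let $A_0(z,\xi)$ be the block companion matrix with blocks $|\xi|\,\Id$ just above the diagonal, and with last row $\bigl(-p_j|\xi|^{j+1-m}\bigr)_{0\leq j<m}$. It is homogeneous of degree $1$ in $\xi$.
The pencil $\sigma-A_0$ is obtained from $\mathrm{diag}(p,\Id,\dots,\Id)$ by multiplying on both sides by matrix polynomials in $\sigma$ with polynomial inverses.
So \textbf{(H-1)} implies that $\prod_j(\sigma-\lambda_j)\,(\sigma-A_0)^{-1}$ has no poles. Integrating over a large circle gives
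\begin{equation}\label{eq:annih}
\prod_j(A_0-\lambda_j)=0 .
\end{equation}

Fix $\xi_0\in\mathbb S^{n-1}$. Around the distinct values $\lambda^0$ taken by the $\lambda_j$ at $(0,\xi_0)$, draw disjoint closed discs, so small that those with non-real center do not meet $\R$.
On a small neighborhood of $(0,\xi_0)$, each $\lambda_j$ stays in the concentric disc of half the radius. The Riesz projectors
$$\Pi=\frac1{2\pi i}\oint(\sigma-A_0)^{-1}\,d\sigma$$
of these discs have sum $\Id$. They are smooth in $\xi$, and they are $C^\omega$ in $z$ together with their $\xi$-derivatives.
If $\lambda_j$ lies outside a given disc, then $A_0-\lambda_j$ is invertible on the range of the corresponding $\Pi$. So \eqref{eq:annih} gives
$$\Pi\prod_{\lambda_j\ \text{in the disc}}(A_0-\lambda_j)=0 .$$
By \textbf{(H-2)} and \textbf{(H-3)}, this product consists either of one factor with $\lambda_j$ real, or of at most $d$ factors with $\lambda_j$ non-real.
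If $P$ is elliptic, the projectors of the discs with real center vanish near $(0,\xi_0)$, and we discard them.

We cover $\mathbb S^{n-1}$ by finitely many such neighborhoods, all valid for $z$ in a closed ball $\mc B$ centered at $0$. We extend everything to $z\in\R^{1+n}$ by composing with the projection onto $\mc B$.
This preserves both the algebraic identities and the $C^\omega$ regularity. We extend in $\xi$ by homogeneity, with degree $0$ for $\Pi$ and degree $1$ for $\lambda_j$.

Let $\chi(\xi)$ be smooth, with values in $[0,1]$, equal to $0$ for $|\xi|\leq1$ and to $1$ for $|\xi|\geq2$, and put $A=\chi A_0$.
Let $\theta$ run over a partition of unity on the sphere subordinate to the covering. As the symbols $\Pi_k$ we take all the products $\chi\theta\Pi$, and we add $(1-\chi)\Id$ to one of them.
For each $\theta$, choose a smooth $\theta_1$ with values in $[0,1]$, supported in the same neighborhood and equal to $1$ on the support of $\theta$. We replace each $\lambda_j$ by the global symbol
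$$\chi\theta_1\lambda_j+(1-\chi\theta_1)\,\lambda^0\jp\xi,\qquad\lambda^0=\lambda_j(0,\xi_0).$$
This symbol is real if $\lambda^0$ is real. Otherwise, its imaginary part is at least $c\jp\xi$ in absolute value. Thus $A$ satisfies \textbf{(S)}, and type (R) does not occur if $P$ is elliptic.

\subsection{Conclusion}

Fix $T>0$ so small that the set $\{|x|^2\leq t\leq T\}$ lies inside $\mc B$ and inside the neighborhood where the assumptions on $u$ hold. Extend $u$ by zero to $\{t<T\}$, and set
$$U=\bigl(\jp D^{m-1-j}D_t^ju\bigr)_{0\leq j<m}.$$
Then $U\in L^2(0,T;H^1)\cap H^1(0,T;L^2)$, $U(0)=0$, and $\sum_{|\alpha|<m}\|D^\alpha u\|\leq C\|U\|$.
If $|\xi|$ is replaced by $\jp\xi$ in the definition of $A_0$, the resulting symbol $A_1$ satisfies $D_tU-A_1(z,D_x)U=(0,\dots,0,Pu)$, and $A_1(z,D_x)-A(z,D_x)$ is bounded on $L^2$. So \eqref{eq:ineq} gives
$$\bigl\|\p_tU-iA(z,D_x)U\bigr\|\leq C\|U\|\qquad\mbox{for almost every } t\in[0,T].$$

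Let $\zeta(t)$ be smooth, equal to $1$ on $[0,2T/3]$ and to $0$ near $T$. For every large $K$, Proposition \ref{p:weights} provides a weight to which Theorem \ref{t:carleman} applies.
We use \eqref{eq:carleman} for $\zeta U\in\mc H$, and we absorb the term $C\int e^{2\phi}\|\zeta U\|^2$ in the left-hand side. Since $\phi$ is decreasing and nonnegative, we get
$$e^{2\phi(T/3)}\int_0^{T/3}\|U\|^2\,dt\leq C\,e^{2\phi(2T/3)}\int_0^T\|U\|_{H^1}^2\,dt,$$
with $C$ independent of $K$. But $\phi(T/3)-\phi(2T/3)\geq KT/3$, because $\tau\geq K$. Letting $K\to\infty$, we obtain $u=0$ for $t<T/3$. This proves Theorem \ref{t:uniq}. \qed

\section{Sharpness of the condition on the modulus}\label{s:counter}

In Subsections \ref{ss:rate}--\ref{ss:glue} we assume that $(O_1)$ fails, and we prove Theorem \ref{t:counter}. We glue together modes which depend alternately on $x_1$ and on $x_2$, as Pli\'s did \cite{Plis}.
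Some of our modes are exponential, like his. The others oscillate and decay by resonance, in the spirit of \cite{CDS,CJS}.

\subsection{The rate of decay}\label{ss:rate}

Let $b(y):=\sqrt y/\log y$ for $y\geq e^4$. This function is increasing and larger than $1$.

\begin{lemma}\label{l:rate}
There are a function $\kappa$ and a smooth positive function $h$, defined for large $y$, such that $\sqrt y\leq\kappa(y)=o(y)$ and
\begin{gather}
\int^\infty\frac{dy}{h(y)}<+\infty,\qquad cy\leq h(y)\leq Cy^2,\qquad|h^{(j)}(y)|\leq C_j\,h(y)\,y^{-j},\label{eq:h1}\\
h(y)\leq C\Bigl(\ell\bigl(e^{\kappa(y)}\bigr)+y\,\ell\bigl(b(y)\bigr)\Bigr).\label{eq:h2}
\end{gather}
\end{lemma}

\begin{proof}
The denominator in $(O_1)$ is at most $2y\,\ell(e^y)$. So the failure of $(O_1)$ gives $\int^\infty dr/(r\,\ell(r)\log r)<\infty$.
With $r=b(y)$ we have $dy/y=2\,dr/r+2\,dy/(y\log y)$ and $dy/y\leq4\,dr/r$. Hence
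$$\int_{e^4}^Y\frac{dy}{y\,\ell(b(y))}\leq2\int_1^{\sqrt Y}\frac{dr}{r\,\ell(r)}+8\int_{b(e^4)}^\infty\frac{dr}{r\,\ell(r)\log r}=\int_1^Y\frac{dy}{y\,\ell(\sqrt y)}+C .$$
Thus the nonnegative function $1/(y\ell(b(y)))-1/(y\ell(\sqrt y))$ is integrable. It follows that
$$\int^\infty\frac{dy}{\ell(e^{y/j})+y\,\ell(b(y))}<+\infty$$
for $j=1$. The same then holds for every integer $j\geq1$, by the substitution $y=js$ and monotonicity.

Choose a strictly increasing sequence $Y_j\geq\max(j^2,e^4)$ such that the $j$-th integral, taken over $[Y_j,\infty[$, is at most $2^{-j}$.
Let $\kappa_0(y)=y/j$ on $[Y_j,Y_{j+1}[$, and let $\kappa(y)=\sup_{[Y_1,y]}\kappa_0$. Then $\sqrt y\leq\kappa(y)=o(y)$.
The function $H(y):=\ell(e^{\kappa(y)})+y\,\ell(b(y))$ is nondecreasing, and $1/H$ is integrable. Define $h$ by
$$\frac1{h(y)}:=\int_{Y_1}^\infty\frac s{(s+y)^2}\,\frac{ds}{H(s)},\qquad y\geq2Y_1 .$$
The function $1/h$ is integrable by Fubini's theorem. The bound $h\geq cy$ follows from $s/(s+y)^2\leq1/(4y)$. Restricting the integral to $[Y_1,2Y_1]$ gives $h\leq Cy^2$, and restricting it to $[y/2,y]$ gives \eqref{eq:h2}.
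Differentiating under the integral sign gives $|(1/h)^{(j)}|\leq C_jy^{-j}/h$, which implies the last bound in \eqref{eq:h1}.
\end{proof}

\subsection{The two kinds of modes}

For small $t>0$, define $y=y(t)$ by $t=\int_y^\infty ds/h(s)$. Then $y'=-h(y)$, and $y\to\infty$ as $t\to0$. Starting from a large $y_1$, set
$$\delta_k=\sqrt{y_k}\,\log y_k,\qquad y_{k+1}=y_k+\delta_k,\qquad\tau_k=h(y_k),\qquad\Phi_k(t)=y(t)+\frac{(y(t)-y_k)^2}{y_k}.$$
The ratios $\delta_{k+1}/\delta_k$ are as close to $1$ as we wish if $y_1$ is large. From now on, constants do not depend on $k$. Where $|y-y_k|\leq\delta_k$, the bounds \eqref{eq:h1} give
\begin{equation}\label{eq:Phi}
\Phi_k'=-\tau_k\bigl(1+O(\delta_k/y_k)\bigr),\qquad|y^{(j)}|+|\Phi_k^{(j)}|\leq C_j\,\tau_k^j\,y_k^{1-j}\quad(j\geq1).
\end{equation}
Let $I_k$ be the interval of those $t$ for which $|y(t)-y_k|\leq\frac9{10}\delta_k$. Then $I_k\cap I_{k'}=\emptyset$ for $|k-k'|\geq2$.

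\begin{lemma}\label{l:modes}
There are numbers $\xi_k\geq\tau_k$ and $r_k\geq\tau_k/\delta_k\geq1$, with $\log\xi_k=o(y_k)$, and real smooth functions $f_k$, $e_k$ on $I_k$, such that
\begin{gather}
f_k^{(4)}=(1+e_k)\,\xi_k^4\,f_k,\qquad|e_k|\leq C\,\omega(1/r_k),\qquad|e_k'|\leq C\,\ell(r_k),\label{eq:mode1}\\
|f_k^{(j)}|\leq C_j\,\xi_k^j\,e^{-\Phi_k}\quad(j\geq0),\qquad|f_k|+\xi_k^{-1}|f_k'|\geq c\,e^{-\Phi_k}.\label{eq:mode2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:h1}, $\tau_k/\delta_k\geq c\,b(y_k)$, which is large. By \eqref{eq:h2}, for each $k$ at least one of the following two cases occurs.

\emph{Case 1: $\tau_k\leq Cy_k\,\ell(b(y_k))$.} Take $\xi_k=\tau_k$, $r_k=\tau_k/\delta_k$ and $f_k=e^{-\Phi_k}$. Then \eqref{eq:mode2} follows from \eqref{eq:Phi}. The equation holds with
$$(1+e_k)\,\tau_k^4=\Phi_k'^{\,4}-6\,\Phi_k'^{\,2}\,\Phi_k''+3\,\Phi_k''^{\,2}+4\,\Phi_k'\,\Phi_k'''-\Phi_k^{(4)} .$$
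By \eqref{eq:Phi}, $|e_k|\leq C\delta_k/y_k=C\tau_k/(y_kr_k)$ and $|e_k'|\leq C\tau_k/y_k$. Since $r_k\geq c\,b(y_k)$, we have $\tau_k/y_k\leq C\ell(r_k)$. This proves \eqref{eq:mode1}.

\emph{Case 2: $\tau_k\leq C\,\ell(e^{\kappa(y_k)})$.} Take $\xi_k=r_k=e^{\kappa(y_k)}$. Then $\tau_k/\xi_k\leq Cy_k^2e^{-\sqrt{y_k}}$ is small.
Fix a smooth real function $\Theta$ with $\Theta(s+\pi)=\Theta(s)+\pi$ and $\Theta=0$ on $[-1,1]$. Set
$$\Psi_k(t)=\Phi_k\bigl(\xi_k^{-1}\Theta(\xi_kt)\bigr),\qquad f_k(t)=e^{-\Psi_k(t)}\sin(\xi_kt).$$
Since $\xi_k^{-1}\Theta(\xi_kt)=t+O(1/\xi_k)$, the bounds \eqref{eq:Phi} apply at this point when $t\in I_k$. They give
$$\Psi_k=\Phi_k+O(\tau_k/\xi_k),\qquad|\Psi_k^{(j)}|\leq C_j\,\tau_k\,\xi_k^{j-1}\quad(j\geq1),$$
and \eqref{eq:mode2} follows. By the Leibniz formula, the function
$$g_k:=\xi_k^{-4}\,e^{\Psi_k}\bigl(f_k^{(4)}-\xi_k^4f_k\bigr)=\sum_{j=1}^4\binom4j\,\xi_k^{-j}\,e^{\Psi_k}\bigl(e^{-\Psi_k}\bigr)^{(j)}\,\sin^{(4-j)}(\xi_kt)$$
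satisfies $|g_k|\leq C\tau_k/\xi_k$ and $|g_k'|\leq C\tau_k$. It vanishes where $|\sin(\xi_kt)|<\sin1$, because $\Psi_k$ is locally constant there.
So $e_k:=g_k/\sin(\xi_kt)$ is smooth and obeys the same two bounds. As $\tau_k\leq C\ell(r_k)$, this proves \eqref{eq:mode1}.
\end{proof}

\subsection{Gluing the modes: proof of Theorem \ref{t:counter}}\label{ss:glue}

Take real functions $\chi\in C_0^\infty(]-\frac45,\frac45[)$, equal to $1$ on $[-\frac34,\frac34]$, and $\wt\chi\in C_0^\infty(]-\frac9{10},\frac9{10}[)$, equal to $1$ on $[-\frac45,\frac45]$.
Let $\chi_k(t)$ and $\wt\chi_k(t)$ be their values at $(y(t)-y_k)/\delta_k$, extended by zero outside $I_k$. By \eqref{eq:Phi}, their $j$-th derivatives are $O((\tau_k/\delta_k)^j)$.
Let $\iota(k)=1$ for odd $k$ and $\iota(k)=2$ for even $k$. We define
$$u=\sum_k\xi_k^{-3}\,\chi_k(t)\,f_k(t)\,e^{i\xi_kx_{\iota(k)}},\qquad c_1=\sum_{k\ \mathrm{odd}}\wt\chi_k\,e_k,\qquad c_2=\sum_{k\ \mathrm{even}}\wt\chi_k\,e_k .$$
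These functions vanish for $t\leq0$. We consider $u$ for $t<t_1$, where $y(t_1)=y_1$.

\emph{Regularity of the coefficients.} By \eqref{eq:mode1} and $\tau_k/\delta_k\leq r_k$, the function $\wt\chi_ke_k$ is $O(\omega(1/r_k))$ and its derivative is $O(\ell(r_k))$.
So its increments over a step $s\leq1$ are bounded by
$$C\min\bigl(\omega(1/r_k),\,s\,\ell(r_k)\bigr)\leq C\,\omega(s).$$
The terms of $c_1$ have disjoint supports, and so do those of $c_2$. Hence $c_1,c_2\in C^\omega(\R)$.

\emph{Regularity of the solution.} At most two terms of $u$ are non-zero at any time. The derivatives of order $j$ of the $k$-th term are $O(\xi_k^j\,e^{-y_k+\delta_k})$.
This tends to $0$ as $k\to\infty$, because $\log\xi_k=o(y_k)$. Hence $u\in C^\infty$.

\emph{A lower bound.} Suppose that $|y(t)-y_k|\leq\delta_k/3$. Near such a time $\chi_k=1$, and the $k$-th term is the only one which depends on $x_{\iota(k)}$. So \eqref{eq:mode2} gives
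\begin{equation}\label{eq:lower}
\bigl|\p_{x_{\iota(k)}}^3u\bigr|+\bigl|\p_t\p_{x_{\iota(k)}}^2u\bigr|=|f_k|+\xi_k^{-1}|f_k'|\geq c\,e^{-\Phi_k}.
\end{equation}
In particular $0\in\mathrm{supp}\,u$.

\emph{The differential inequality.} On the support of $\chi_k$ we have $c_{\iota(k)}=e_k$. Therefore, by \eqref{eq:mode1},
$$Pu=\sum_k\xi_k^{-3}\,\bigl([\p_t^4,\chi_k]f_k\bigr)\,e^{i\xi_kx_{\iota(k)}} .$$
The $k$-th term is bounded by $C\tau_ke^{-\Phi_k}$, and it is supported where $\frac34\delta_k\leq|y-y_k|\leq\frac45\delta_k$.
At such a time $t<t_1$, one of the indices $k'=k\pm1$ satisfies $|y-y_{k'}|\leq\delta_{k'}/3$. For this index,
$$\Phi_k-\Phi_{k'}\geq\tfrac9{16}\log^2y_k-\tfrac19\log^2y_{k'}\geq\tfrac13\log^2y_k .$$
Since $\tau_k\leq Cy_k^2$, we get $\tau_ke^{-\Phi_k}\leq Ce^{-\Phi_{k'}}$. Using \eqref{eq:lower} for $k'$, we conclude that $|Pu|\leq C\sum_{|\alpha|=3}|D^\alpha u|$. This proves Theorem \ref{t:counter}. \qed

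\subsection{Osgood's condition is not enough: proof of Proposition \ref{p:gap}}

Let $Y_1=10$, $Y_{j+1}=\exp(Y_j^3)$ and $J_j=[Y_j,2Y_j^2]$. For $y\geq0$, set
$$G(y)=\min\Bigl(y^2,\ Y_j^2\exp\bigl((y-Y_j^2)_+\bigr)\Bigr)\ \mbox{ on } J_j,\qquad G(y)=\max(4,y^2)\ \mbox{ elsewhere.}$$
Then $G$ is continuous and piecewise smooth, with $0\leq G'\leq G$. So $\omega_0(s):=s\,G(\log(1/s))$ is nondecreasing on $]0,1]$, and $\omega_0(s)/s$ is nonincreasing.
Such a function is within a factor $2$ of its least concave majorant. Adding $s$ to this majorant and normalizing, we get a modulus of continuity $\omega$ for which $\ell(e^y)$ is comparable to $G(y)$.
In particular $\omega(s)=O(s\log^2s)$ as $s\to0$.

We have $G=Y_j^2$ on $[Y_j,Y_j^2]$, so $\int_{J_j}dy/G\geq1/2$ for every $j$. Hence $\int^\infty dy/\ell(e^y)=+\infty$, which is \eqref{eq:Osgood}.

On the other hand, $\ell(e^y)\geq cy^2$ outside the intervals $J_j$. If $y\in J_j$ with $j\geq2$, then $\frac12\log y$ lies strictly between $2Y_{j-1}^2$ and $Y_j$. Therefore
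$$y\,\ell(\sqrt y)\geq c\,y\,G\bigl(\tfrac12\log y\bigr)=\tfrac c4\,y\log^2y .$$
So the denominator in $(O_1)$ is at least a constant times $y\log^2y$ for all large $y$, and $(O_1)$ fails. \qed

\end{document}
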